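# The Viscosity Divergence in the Hole Theory of Liquids: An Exact Law in the Free Volume and the Communal Entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rise of the viscosity of a supercooled liquid is usually attributed to a loss of free volume or of entropy. Gujrati has proposed to unite the two views by taking the communal entropy $S^{\rm comm}$ proportional to the free volume $V_{\rm f}$ and inserting this in the empirical Doolittle equation. We replace both steps by derivations within the hole theory. The ratio $S^{\rm comm}/V_{\rm f}$ is fixed by the work needed to form a hole, and it diverges as the liquid jams. For randomly mixed holes of fraction $q$ obeying the two-hole Kob–Andersen cage rule in $d\ge2$ dimensions, we prove that the inverse self-diffusion coefficient, the inverse collective diffusion coefficient and the cage time all diverge as $\exp[(\gamma_d+o(1))q^{-1/(d-1)}]$. The constant is explicit, with $\gamma_2=\pi^2/9$ and $\gamma_3\simeq2.977$. Earlier upper and lower bounds on the exponent differed by a diverging factor. The Doolittle and Adam–Gibbs laws follow with exact coefficients for $d=2$, and both acquire the power $1/2$ for $d=3$.

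## I. INTRODUCTION

### A. Viscosity as a Function of State

#### 1. Two Laws and Their Proposed Unification

The viscosity $\eta$ of a liquid grows by many orders of magnitude on the approach to vitrification. The laws of Doolittle [1] and of Adam and Gibbs [2] describe this growth by

$$\ln(\eta/\eta_0)=\gamma v_{\rm m}/v_{\rm f},\qquad \ln(\eta/\eta_0)=B_{\rm AG}/Ts. \tag{1}$$

Here $v_{\rm m}$ is the molecular volume, $v_{\rm f}$ is the free volume per particle, and $s$ is a suitable entropy per particle. Gujrati [3] argued that the relevant entropy is the *communal entropy*, gained when particles can leave their cells, and that

$$S^{\rm comm}=\sigma V_{\rm f},\qquad \sigma=S/V. \tag{2}$$

The two quantities then vanish together, and the first law turns into the second. In that argument, (2) rests on an appeal to extensivity, and the Doolittle law is assumed. The divergence itself is therefore not derived.

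#### 2. Can the Divergence be Derived?

A derivation needs a dynamics. The standard dynamics of caged particles and conserved holes is that of Kob and Andersen (KA) [4], whose kinship with free volume ideas is well recognized [5]. For a hole fraction $q$, we write

$$a=q^{-1/(d-1)},\qquad \Lambda=\ln(1/q).$$

Throughout, $q$ is small in all dynamical statements, and $c,C$ denote positive constants that depend only on $d$.

Toninelli, Biroli and Fisher [6] found the crossover length of the two-dimensional model. From a physical picture of rare mobile droplets, they predicted $\ln(1/D_{\rm s})\simeq\pi^2/(9q)$ for the self-diffusion coefficient. Positivity of $D_{\rm s}$ is proved in Ref. [7]. The best rigorous estimates we know of for $D_{\rm s}$ and the collective coefficient $D_{\rm c}$ are due to Ertul and Shapira [8] and Shapira [9], building on Ref. [10]:

$$ca\le\ln(1/D_{\rm s})\le Ca\Lambda^d,\qquad ca\le\ln(1/D_{\rm c})\le Ca\Lambda^2. \tag{3}$$

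They leave open whether a Doolittle law holds, even for $d=2$. A sharp law was proved by Hartarsky, Martinelli and Toninelli [11] for the Fredrickson–Andersen spin model. That model creates and destroys holes and has no particle transport.

### B. The Main Result

Let $\tau$ be the time a particle needs to leave its cage, defined in Sec. II. We prove the following.

*For every $d\ge2$, and for $\Theta$ equal to any of $1/D_{\rm s}$, $1/D_{\rm c}$ and $\tau$,*

$$\ln\Theta=\frac{\gamma_d+o(1)}{q^{1/(d-1)}}\qquad(q\to0), \tag{4}$$

*where $\gamma_d=d\lambda_d$ and $\lambda_d$ is the integral (9). Moreover,*

$$\ln\Theta\le\gamma_da+C\sqrt a\,\Lambda^2\quad(d\ge2),\qquad \ln\Theta\ge\frac{\pi^2}{9q}-\frac C{\sqrt q}\quad(d=2). \tag{5}$$

This closes the gap in (3), proves the prediction of Ref. [6], and extends it to all dimensions.

Section II collects the definitions and the published results we use. The communal entropy is treated in Sec. III. We bound the fluidity from above in Sec. IV, construct a mobile droplet in Sec. V, and use it in Sec. VI to bound the fluidity from below. Section VII returns to the laws (1). The last section discusses the results and their limitations.

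## II. REVIEW OF THE CONCEPTS AND RESULTS USED

### A. Holes and the Cage Rule

The cells have unit volume and form the lattice $\mathbb Z^d$. A cell $x$ holds a particle ($\omega_x=1$) or a hole ($\omega_x=0$). We identify $V_{\rm f}$ with the number of holes, so that $v_{\rm f}=q/(1-q)$.

A particle at $x$ jumps at unit rate into a neighboring hole $y$, provided that $x$ has a neighboring hole other than $y$, and $y$ has a neighboring hole other than $x$. Such a jump is *legal*, and so is its reverse. We put $c_b(\omega)=1$ if a legal jump across the bond $b$ is available, and $c_b=0$ otherwise.

The dynamics is reversible for the *random mixing* distribution $\mu$, in which cells are holes independently with probability $q$. We write $\mu_0=\mu(\cdot\,|\,\omega_0=1)$ and $(\theta_x\omega)_y=\omega_{x+y}$. A function is *local* if it depends on finitely many cells.

### B. Three Measures of the Fluidity

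Tag a particle, with position $X$. For a local $f$, put $F(X,\omega)=X_1+f(\theta_X\omega)$, and let $\nabla_b$ denote the change caused by the jump across $b$. The self-diffusion coefficient $D_{\rm s}=\lim_{t\to\infty}\langle X_1(t)^2\rangle/2t$, with $X(0)=0$, satisfies [12]

$$D_{\rm s}=\inf_f\mathcal E(f),\qquad \mathcal E(f)=\tfrac12\sum_b\mu_0\big[c_b\,(\nabla_bF)^2\big]. \tag{6}$$

The collective coefficient governs the redistribution of free volume. It is given by [9,12]

$$D_{\rm c}=\frac1{2q(1-q)}\inf_f\sum_{\alpha=1}^d\mu\big[c_{b_\alpha}(\nabla_{b_\alpha}\Phi)^2\big],\qquad \Phi(\omega)=\sum_x\big[x_1\omega_x+f(\theta_x\omega)\big], \tag{7}$$

where $b_\alpha=\{0,e_\alpha\}$. Only differences of $\Phi$ occur, and these are finite sums.

The *cage time* $\tau$ is the first time at which $\langle X_1(t)^2\rangle=1$. To estimate it, let $Y(t)$ be the increment of $F$ over $[0,t]$. Given the state at time $t$, the increments over $[0,t]$ and $[t,2t]$ are independent, and by reversibility their means are opposite. Hence $\langle Y(2t)^2\rangle\le2\langle Y(t)^2\rangle$. Iterating towards long times with $f=0$, and towards short times with any local $f$, gives

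$$2D_{\rm s}t\le\langle X_1(t)^2\rangle\le4\mathcal E(f)\,t+8\mu_0[f^2]. \tag{8}$$

### C. Bootstrap Percolation

Start from the holes in a box, and repeatedly empty every cell that has at least two empty neighbors. The box is *spanned* if this empties it completely. Its *size* is its longest side. We use three standard facts [13].

- **(B1)** If two spanned boxes intersect, the smallest box containing both is spanned.
- **(B2)** A spanned box of size at least $j$ contains a spanned box of size between $j$ and $2j$.
- **(B3)** A spanned box has no two consecutive layers without holes. A box of size $j$ is therefore spanned with probability at most $(2qj^{d-1})^{\lfloor j/2\rfloor}$.

Define

$$\beta(u)=\frac{u+\sqrt{4u-3u^2}}2,\qquad g(z)=-\ln\beta(1-e^{-z}),\qquad \lambda_d=\int_0^\infty g(z^{d-1})\,dz. \tag{9}$$

The function $\beta$ increases on $[0,1]$ and satisfies $u\le\beta\le1$, so $g$ decreases. One has $\lambda_2=\pi^2/18$ and $\lambda_3\simeq0.9924$ [14,15].

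Let $q_{\rm c}(n)$ be the hole fraction at which a cube of side $n$ is spanned with probability $1/2$. Then

$$q_{\rm c}(n)=\Big[\frac{\lambda_d+o(1)}{\ln n}\Big]^{d-1}\quad(d\ge2),\qquad q_{\rm c}(n)\ge\frac{\lambda_2}{\ln n}-\frac C{(\ln n)^{3/2}}\quad(d=2). \tag{10}$$

The first statement is due to Holroyd [14] for $d=2$, and to Balogh, Bollobás, Duminil-Copin and Morris [15] in general. The second is due to Hartarsky and Morris [16].

## III. FREE VOLUME AND COMMUNAL ENTROPY IN THE HOLE THEORY

### A. Interacting Holes in Internal Equilibrium

A microstate consists of the configuration $\omega$ and the positions of the particles inside their cells. Its entropy splits exactly into the entropy of $\omega$ and the mean entropy of the motion inside the cells given $\omega$. We take the first part as $S^{\rm comm}$, since it is the part lost when no particle may change its cell.

Consider a translation-invariant state in internal equilibrium in the sense of Ref. [3]. Its temperature $T$ need not be that of the medium. Given all other cells, a cell is a hole with probability $p=1/(1+e^{\varepsilon_x/T})$, where $\varepsilon_x$ is the reversible work of forming that hole. We allow any interaction among the holes for which $|\varepsilon_x-\varepsilon|\le J<\varepsilon$. Then

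$$\varepsilon-J\le\frac{TS^{\rm comm}}{V_{\rm f}}\le\varepsilon+J+2T. \tag{11}$$

For the lower bound, the entropy per cell is at least the entropy of one cell given all the others. The latter is at least $\langle(1-\omega_0)\ln(1/p)\rangle\ge q(\varepsilon-J)/T$. For the upper bound, the entropy per cell is at most that of a single cell, which is at most $q(1+\Lambda)$. Finally, $q=\langle p\rangle$ gives $\Lambda\le(\varepsilon+J)/T+\ln2$.

Thus, as long as $(\varepsilon-J)/T$ stays away from zero, the communal entropy and the free volume per cell vanish together, as proposed in Ref. [3].

### B. Random Mixing

In the classical hole theory the cohesive energy depends only on the overall density. Then $J=0$, the state is $\mu$, and $v_{\rm f}=e^{-\varepsilon/T}$. The familiar entropy of mixing per particle, $s^{\rm comm}=(1+v_{\rm f})\ln(1+v_{\rm f})-v_{\rm f}\ln v_{\rm f}$, gives

$$Ts^{\rm comm}=\varepsilon v_{\rm f}+T(1+v_{\rm f})\ln(1+v_{\rm f})=(\varepsilon+T)\,v_{\rm f}\,[1+O(q)]. \tag{12}$$

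The ratio $S^{\rm comm}/V_{\rm f}=\Lambda+1+O(q)$ diverges as $q\to0$. In contrast, $S/V$ stays bounded above whenever the entropy inside a cell does. The coefficient in (2) must therefore be replaced by the one in (12). From here on we assume random mixing.

## IV. CAGES: AN UPPER BOUND ON THE FLUIDITY

### A. Heuristic Picture

A legal jump does not change the region that the bootstrap process can empty. A particle should therefore be confined to a small spanned box until a large one reaches it. Bootstrap arguments of this type appear in Refs. [8,9,11]. We give a version that keeps the exact constant.

### B. Rigorous Support

#### 1. Large Spanned Boxes are Rare

Put $k=\lceil q^{-3}\rceil$. Let $\rho$ be the largest probability of being spanned among boxes of size between $k$ and $2k$. Take $n=\lfloor e^{(\lambda_d-\delta)a}\rfloor$, where $\delta>0$ is small and fixed; for $d=2$ take instead $\delta=C\sqrt q$ with $C$ large. By (10), the cube of side $n$ is spanned with probability at most $1/2$.

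Except with probability $dn^de^{-qk}\to0$, every axis-parallel segment of $k$ cells in this cube contains a hole. In that case an emptied segment of length $k$ empties each adjacent parallel segment, and hence a whole slab. Segments of a second direction inside the slab then empty the cube. So any spanned box of size at least $k$ makes the cube spanned.

The cube contains $\lfloor n/2k\rfloor^d$ disjoint copies of the box that attains $\rho$. If $\rho\lfloor n/2k\rfloor^d\ge1$, the cube would be spanned with probability at least $1-e^{-1}-o(1)>1/2$. Therefore

$$\rho\le(4k/n)^d\le q^{-C}e^{-(\gamma_d-d\delta)a}. \tag{13}$$

#### 2. The Cage of a Particle

Call $(X,\omega)$ *caged* if no spanned box containing $X$ has size between $k$ and $2k$. Call a box *small* if its size is less than $k$. The *cage* $R$ is the union of $\{X\}$ and all small spanned boxes containing $X$. If the state is caged and at least one such box exists, (B1) shows that $R$ is itself a small spanned box.

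*A legal jump between two caged states leaves $R$ unchanged.*

Let a particle jump from $x$ to $y$, and let $x',y'$ be neighboring holes that make this legal. The smallest box $Q$ containing $x',x,y,y'$ has size at most $4$. It is spanned both before and after the jump.

Suppose first that the tag lies in no small spanned box in either state. Then $X\notin Q$, the tag does not move, and $R=\{X\}$ in both states.

Otherwise, reversing the jump if necessary, we may assume that $R$ is a spanned box before the jump. If $R$ contains neither $x$ nor $y$, its contents do not change. If it contains one of them, the smallest box containing $R$ and $Q$ is spanned and has size at most $2k$. That box must be small, which forces $Q\subset R$. In both cases $R$ is still spanned after the jump and still contains the tag. The new cage therefore contains the old one, and the reverse jump gives the opposite inclusion. This proves the statement.

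#### 3. The Test Function

Let $F$ be the smallest first coordinate of a cell of $R$. It has the form required in (6), with $f$ local and $|f|\le k$. Only $Ck^d$ bonds can change $F$, and only when the state before or after the jump is not caged. The probability of not being caged is at most $Ck^{2d}\rho$. By reversibility,

$$D_{\rm s}\le\mathcal E(f)\le q^{-C}\rho. \tag{14}$$

In (7) we use the local function $\omega_0f(\omega)$, for which $\Phi$ is the sum of $F$ over all particles. A given jump affects at most $Ck^d$ terms, so the same reasoning gives $D_{\rm c}\le q^{-C}\rho$.

For the cage time, note that $|f|$ is at most the size $j$ of the largest small spanned box containing the origin, and that $f=0$ if there is none. Since the origin is occupied, $j\ge2$. Put $j_0=\lceil q^{-1/(2d)}\rceil$, so that $2qj^{d-1}\le\sqrt q$ for $j\le2j_0$. We use (B3) for $j\le j_0$, and (B2) followed by (B3) for larger $j$:

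$$\mu_0[f^2]\le C\sum_{j=2}^{j_0}j^{2d+2}q^{\lfloor j/2\rfloor/2}+q^{-C}q^{\lfloor j_0/2\rfloor/2}\longrightarrow0.$$

Then (8) gives $\tau\ge1/[8\mathcal E(f)]$. With (13) and (14), this proves all the lower bounds on $\ln\Theta$ in (4) and (5).

## V. A MOBILE DROPLET

### A. Heuristic Picture

A droplet that can move through typical surroundings needs of order $a$ holes. If they must pass through prescribed positions, such as an empty frame, each costs a factor $q$. This puts a spurious power of $\Lambda$ in the exponent.

We therefore prescribe only a small *core* and surround it by nested strips in which the holes remain disordered. This geometry comes from bootstrap percolation [14] and is used in Ref. [11]. We add two ingredients to make it move with conserved holes. The core serves as a store of particles. The motion is arranged so that each level of the nesting is only slightly disturbed at any instant.

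### B. The Core

For a face of a box, let $L$ be the layer of cells just outside it, with the same cross section, and let $L'$ be the next layer. A layer is *open* if it contains a hole, and *closed* otherwise. We consider two operations.

- **(F)** *Flip* a cell $x\in L$ between particle and hole, provided that $(L\cup L')\setminus\{x\}$ contains a hole.
- **(S)** *Slide* the box with its contents one step into $L$, provided that $L$ contains exactly one hole. The contents of $L$ reappear in the layer vacated behind the box.

Let $r=3r'+2$. In the cube $\{1,\dots,r\}^d$, the $r'^d$ cells whose coordinates are all multiples of $3$ are *parking cells*, listed in a fixed order. A *core* is a translate of this cube in which an initial part of the list is occupied and all other cells are holes. The tagged particle occupies the first parking cell. The number of particles in the core is its *load*.

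*The core can perform (F) and (S) by legal jumps, a flip being compensated in the load. This holds as long as the load before and after lies between $1$ and $r'^d-r^{d-1}$.*

The non-parking cells of the core form a connected set, and every cell of the core has at least two non-parking neighbors in it. A single particle can therefore walk legally from any non-parking cell to the first vacant parking cell.

A particle in $L$ that has a neighboring hole in $L\cup L'$ can legally jump into the core and be parked. Since $L$ is connected, one hole in $L\cup L'$ suffices to empty all of $L$ in this way. The configurations before and after (F) lead to the same configuration with $L$ empty, so they are legally connected.

For (S), we empty $L$ and then move each parked particle one step towards $L$. These steps are legal, because the neighboring cells in a perpendicular direction are holes. The result is the displaced core with an empty layer behind it. We fill that layer by running the emptying procedure backwards. This proves the statement.

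### C. Movers

We now ignore the load, and return to it in Sec. VI. A *pattern* is a configuration in which the core is marked and shown empty. A *core move* is an operation (F) or (S) of the core. The reverse of a core move is a core move.

An *edit* is either a flip of one cell, or a cyclic shift of the contents of some box along an axis by any number of steps. Edits need not be legal, since they serve only to measure distance. The inverse of an edit is an edit.

A *mover of cost $m$* is a pattern $\mathsf A$ on a box containing the core, with the following property. In any surroundings and on every face, the operations (F) and (S) of this box can be carried out by a sequence of core moves. Every pattern in the sequence lies within $m$ edits of the first, and all changes and edits are confined to the box and $L$. The core itself is a mover of cost $1$.

Fix an integer $B\ge1$. A *strip* is a sequence of layers $\mathsf U=(\mathsf u_1,\dots,\mathsf u_h)$ such that:

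- each layer has at most $B$ holes;
- the first and last layers are open;
- no two consecutive layers are closed.

### D. Growth of a Mover

*If a strip of matching cross section is attached to a face of a mover $\mathsf A$ of cost $m$, the result $\mathsf A^+=(\mathsf A,\mathsf U)$ is a mover of cost $m+C_1B$. The constant $C_1$ does not depend on $h$ or on the size of $\mathsf A$.*

We build each operation of $\mathsf A^+$ from operations of $\mathsf A$. Call the patterns between successive operations of $\mathsf A$ *stages*. It is enough to show that every stage is within $CB$ edits of the initial pattern, since each operation of $\mathsf A$ strays at most $m$ further.

We call the direction of the strip horizontal, with $\mathsf U$ on the right. Any face other than the left and right ones will be called the top. The symbol $\mathsf o$ denotes a layer with exactly one hole.

#### 1. Rewriting and Traveling

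Let $\mathsf u$ be a layer adjacent to $\mathsf A$ with at most $B$ holes, and suppose that $\mathsf u$ or the layer beyond it is open. Then $\mathsf A$ can *rewrite* $\mathsf u$ as any $\mathsf o$, by first creating the hole of $\mathsf o$ and then removing the others. This takes at most $B+1$ operations (F) and can be reversed.

It follows that $\mathsf A$ can *travel* through the strip. From

$$(\mathsf u_1,\dots,\mathsf u_{j-1},\mathsf A,\mathsf u_j,\dots,\mathsf u_h), \tag{15}$$

it rewrites $\mathsf u_j$ as $\mathsf o$, slides to the right, and rewrites the $\mathsf o$ behind it as $\mathsf u_j$. Both rewritings are allowed, because a closed $\mathsf u_j$ has two open neighbors in the strip. Each pattern (15) is one cyclic shift away from $(\mathsf A,\mathsf U)$. All stages of the journey are therefore within $CB$ edits of its start.

#### 2. Flips

On the left face, (F) for $\mathsf A^+$ is just (F) for $\mathsf A$. For the right face, $\mathsf A$ travels there, flips the cell and returns.

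Now let $L,L'$ lie beyond the top face. The horizontal width of $\mathsf A$ is at least $2$. By traveling and returning, it can therefore flip any $y\in L$ for which $L\cup L'$ has another hole whose horizontal coordinate differs from that of $y$ by at most $1$.

To flip $x$, choose a hole $y_0\ne x$ in $L\cup L'$ that is horizontally nearest to $x$. If their horizontal distance is at most $1$, we are done. Otherwise choose cells $y_1,\dots,y_i$ of $L$, one at each horizontal position strictly between $y_0$ and $x$, in order. They are all occupied. Create a hole at $y_1$, then create one at $y_2$ and refill $y_1$, and continue until the extra hole is at $y_i$. Flip $x$, and undo the walk. At most three cells of $L$ are altered at any stage.

#### 3. Horizontal Slides

Start from $(\mathsf A,\mathsf U,\mathsf o)$ and let $\mathsf A$ travel to the right end of the strip. This gives the case $j=h$ of

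$$(\mathsf u_1,\dots,\mathsf u_j,\mathsf A,\mathsf o,\mathsf u_{j+1},\dots,\mathsf u_h). \tag{16}$$

Rewrite the $\mathsf o$ on the right as $\mathsf u_j$, rewrite the $\mathsf u_j$ on the left as $\mathsf o$, and slide to the left. The rewritings are allowed as before, and the result is (16) with $j$ lowered by one. At $j=0$, one slide to the right gives $(\mathsf o,\mathsf A,\mathsf U)$, as required.

Each pattern (16) is two cyclic shifts away from the initial one. The slide of $\mathsf A^+$ to the left is the reverse sequence, which costs at most one more edit.

#### 4. Vertical Slides

Let $\mathsf A^+$ occupy the heights $1,\dots,H$, so that $L$ is at height $H+1$. Using the flips already constructed, move the single hole of $L$ to a cell above $\mathsf A$. We then raise the layers of the strip one at a time.

Before round $j$, the horizontal order is that of (15). The layers $\mathsf u_1,\dots,\mathsf u_{j-1}$ have been raised by one step and have particles beneath them. The box $\mathsf A$ and the remaining layers are at their original height. Over them, height $H+1$ has exactly one hole, which is above $\mathsf A$. Round $j$ consists of six steps.

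1. Move the top hole to the rightmost horizontal position above $\mathsf A$.
2. Rewrite $\mathsf u_j$ as a layer with a single hole at height $2$.
3. Slide $\mathsf A$ to the right. Its width is at least $2$, so the top hole is still above it.
4. Slide $\mathsf A$ up. The layer now on its left has heights $2,\dots,H+1$ and exactly one hole.
5. Rewrite that layer as $\mathsf u_j$. This is allowed, because $\mathsf u_j$ or the already raised $\mathsf u_{j-1}$ is open.
6. Slide $\mathsf A$ down.

This produces the situation required before round $j+1$. After round $h$, slide $\mathsf A$ up and let it travel to the left end. Now $\mathsf A^+$ has been raised, and the layer beneath it has exactly one hole. Two more flips put this hole in the position required by (S).

The pattern before each round differs from the initial one by a horizontal cyclic shift, a vertical cyclic shift and the relocation of one hole. A round involves at most $CB$ further edits. This completes the proof of the growth statement.

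## VI. DIFFUSION OF THE DROPLET: A LOWER BOUND ON THE FLUIDITY

### A. Droplets and Good Blocks

We choose

$$B=\lceil30\Lambda\rceil,\qquad h=\lceil\sqrt a\,\Lambda\rceil,\qquad K=\lceil a(2\Lambda)^{1/(d-1)}/h\rceil,$$

$$M=(dK+2)C_1B,\qquad r'=\lceil(8M)^{1/d}\rceil,\qquad \ell=r+Kh.$$

For small $q$ these satisfy

$$K\le C\sqrt a,\qquad M+r^d\le C\sqrt a\,\Lambda,\qquad r^{d-1}\le M,\qquad 2\Lambda\le q\ell^{d-1}\le3\Lambda. \tag{17}$$

Tile the lattice with cubic *blocks* of side $\ell$. Place a core of load $\lfloor r'^d/2\rfloor$ in a corner of block $0$. Attach strips of $h$ layers in the directions $e_1,\dots,e_d$ in turn, and do this $K$ times. Any configuration of the block so obtained is a *droplet*, and $\mathcal D$ is the event that block $0$ holds one. By Sec. V, its pattern is a mover of cost $1+dKC_1B$.

A block is *good* if each of its $d\ell$ layers has between $1$ and $B$ holes. By (17), a layer of at most $\ell^{d-1}$ cells has more than $B$ holes with probability at most $(3e\Lambda/B)^B\le q^{30}$. A full layer of a block is closed with probability at most $q^2$. Hence a block is good with probability tending to $1$.

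To estimate $\mu(\mathcal D)$ we follow Ref. [14]. Suppose layers are open independently with probability $u$. The probability $P_j$ that $j$ layers include no two consecutive closed ones obeys

$$P_{j+2}=uP_{j+1}+u(1-u)P_j,\qquad P_0=P_1=1.$$

Since $\beta^2=u\beta+u(1-u)$, induction gives $P_j\ge\beta(u)^j$.

After $j$ complete rounds of strips, each new layer has at least $(r+jh)^{d-1}$ cells. Opening the two end layers of a strip has probability at least $q^2$. The core has probability at least $q^{r^d}$. Given which layers are open, all of them have at most $B$ holes with probability at least $1-d\ell q^{29}\ge1/2$. Thus

$$-\ln\mu(\mathcal D)\le dh\sum_{j=0}^{K-1}g\big(q(r+jh)^{d-1}\big)+C(K+r^d)\Lambda\le\gamma_da+C\sqrt a\,\Lambda^2. \tag{18}$$

In the last step, the term $j=0$ contributes at most $dh\,g(q)\le Ch\Lambda$. The other terms contribute at most $d\int_0^\infty g(qx^{d-1})\,dx=\gamma_da$.

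### B. Exchanging a Droplet with a Good Block

A good block is a strip in every direction. A droplet in block $0$ can therefore travel through a good block $e_\alpha$, with all patterns within $M$ edits of the first.

An edit changes the number of particles by at most one, so the load changes by at most $M$. Since $r'^d\ge8M$ and $r^{d-1}\le M$, the load stays in the range allowed in Sec. V B. We obtain a path of legal jumps, inside the union $U$ of the two blocks, that exchanges their contents. It carries the tag from its initial cell $X_*$ to $X_*+\ell e_\alpha$.

Every configuration on this path differs from one of the patterns in at most $2r^d$ cells. It is therefore within $M+3r^d$ edits of the initial configuration. There are at most $q^{-C}$ different edits of $U$. Including the position of the tag, the number of states within this distance of a given configuration is at most

$$\mathcal N=\exp\big(C\sqrt a\,\Lambda^2\big).$$

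After loops are erased, each path has at most $\mathcal N$ steps. Because the distance is symmetric, each state lies on at most $\mathcal N$ paths. All configurations along a path have the same weight under $\mu$.

Let $f$ be any local function, and let $\Delta_\alpha F$ be the total change of $F$ in the exchange. Let $\mathcal E_\ell(f)$ be the sum in (6) restricted to bonds in $[-2\ell,2\ell]^d$. We fix the configuration outside $U$, apply the Cauchy–Schwarz inequality along each path, and average:

$$\mu\big[\mathbf 1_{\mathcal D}\mathbf 1_{\{e_\alpha\text{ good}\}}(\Delta_\alpha F)^2\big]\le\mathcal N^2\sum_{X\in U}\sum_{b\subset U}\mu\big[\omega_Xc_b(\nabla_bF)^2\big]\le4\ell^d\mathcal N^2\,\mathcal E_\ell(f). \tag{19}$$

### C. Percolation of Good Blocks

We next show that no choice of $f$ makes the left side of (19) small in both directions $\alpha=1,2$. As in Refs. [7,8], we compare with a walk on a percolation cluster. Here the walker is the droplet that carries the tag.

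Let $\pi_i\in\{0,1\}$ be independent variables, each distributed as the indicator of a good block. Let $\nu_\pi$ be the distribution in which block $0$ is drawn from $\mu(\cdot\,|\,\mathcal D)$, and every other block $i$ is drawn from $\mu$ conditioned to be good or not according to $\pi_i$. The function $\psi(\pi)=\nu_\pi[f(\theta_{X_*}\omega)]/\ell$ is bounded.

If $\pi_0=\pi_{e_\alpha}=1$, the exchange followed by a shift of one block maps $\nu_\pi$ to $\nu_{\theta_{e_\alpha}\pi}$. Therefore

$$\nu_\pi[\Delta_\alpha F]=\ell\,G_\alpha,\qquad G_\alpha=\delta_{\alpha1}+\psi(\theta_{e_\alpha}\pi)-\psi(\pi).$$

By Jensen's inequality, the left side of (19) is at least $\mu(\mathcal D)\,\ell^2\langle\pi_0\pi_{e_\alpha}G_\alpha^2\rangle$. We claim that

$$\sum_{\alpha=1}^2\big\langle\pi_0\pi_{e_\alpha}G_\alpha^2\big\rangle\ge\tfrac14. \tag{20}$$

The proof is the usual one for the conductance of a dense random network [17]. Take an $n\times n$ square of blocks in the $(e_1,e_2)$ plane, and suppose it has fewer than $n/2$ disjoint left-to-right crossings by good blocks. By Menger's theorem and planar duality, some self-avoiding top-to-bottom path, with diagonal steps allowed, then contains fewer than $n/2$ good blocks. More than half of its $j\ge n$ blocks are bad. If $p_{\rm b}$ is the probability of a bad block, this event has probability at most $n\sum_{j\ge n}(16\sqrt{p_{\rm b}})^j$. For small fixed $q$, this tends to zero as $n\to\infty$.

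Along any crossing, the increments of $i_1+\psi(\theta_i\pi)$ add up to at least $n-1-2\sup|\psi|$. Disjoint crossings use at most $n^2$ bonds in all. If there are at least $n/2$ of them, the squared increments add up to at least $(n-1-2\sup|\psi|)^2/4$. Taking the mean, dividing by $n^2$ and letting $n\to\infty$ proves (20).

Combining (18), (19) and (20), we find for every local $f$

$$\mathcal E_\ell(f)\ge\exp\big(-\gamma_da-C\sqrt a\,\Lambda^2\big). \tag{21}$$

Since $\mathcal E\ge\mathcal E_\ell$, this proves the upper bound in (5) for $1/D_{\rm s}$. The bound for $\tau$ follows from (8), which gives $\tau\le1/(2D_{\rm s})$.

### D. Redistribution of the Free Volume

Take any $\Phi$ as in (7), and let $\omega^X$ be $\omega$ with the particle at $X$ removed. The function

$$F(X,\omega)=\Phi(\omega)-\Phi(\omega^X)$$

equals $X_1+\hat f(\theta_X\omega)$ for a local $\hat f$, so (21) applies to it.

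If the tag jumps, $\omega^X$ does not change, and $\nabla_bF=\nabla_b\Phi(\omega)$. If another particle jumps, then $\nabla_bF=\nabla_b\Phi(\omega)-\nabla_b\Phi(\omega^X)$, and the jump is also legal in $\omega^X$. Under $\mu_0$, the distributions of $\omega$ and $\omega^0$ are both bounded by $\mu/q$. Translation invariance then gives

$$\mathcal E_\ell(\hat f)\le C\ell^dq^{-1}\sum_{\alpha=1}^d\mu\big[c_{b_\alpha}(\nabla_{b_\alpha}\Phi)^2\big].$$

With (7) and (21), this proves the upper bound in (5) for $1/D_{\rm c}$. The proof of (4) and (5) is complete.

## VII. CONSEQUENCES FOR THEORIES OF THE GLASS TRANSITION

A lattice gas carries no shear stress, so its viscosity must be defined through a transport quantity. We may use the Stokes–Einstein relation $\eta\propto1/D_{\rm s}$, as is customary in free volume theory [18], or a Maxwell relation $\eta\propto\tau$. By (4) the choice does not affect the leading exponent, and we set $\eta/\eta_0=\Theta$.

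### A. Free Volume Theory

Taking $v_{\rm m}$ to be the cell volume, we have

$$\ln(\eta/\eta_0)=(\gamma_d+o(1))\,(v_{\rm m}/v_{\rm f})^{1/(d-1)}. \tag{22}$$

For $d=2$ this is the Doolittle law, and its fitting parameter is determined: $\gamma=\pi^2/9\simeq1.097$. For $d=3$ the leading term is $\gamma_3\sqrt{v_{\rm m}/v_{\rm f}}$, with $\gamma_3\simeq2.977$.

### B. Adam–Gibbs Theory

As $q\to0$ we have $T/\varepsilon\to0$. Equation (12) then turns (22) into

$$\ln(\eta/\eta_0)=(\gamma_d+o(1))\,(\varepsilon/Ts^{\rm comm})^{1/(d-1)}. \tag{23}$$

For $d=2$ this is the Adam–Gibbs law with $B_{\rm AG}=\pi^2\varepsilon/9$. Its factor $T$, which (2) does not supply, cancels the diverging ratio of entropy to free volume. The two laws thus agree in every dimension, once both are raised to the power $1/(d-1)$.

### C. The Kauzmann Point

Reference [3] expands the free volume as $v_{\rm f}\simeq f_{\rm V}(T-T_{\rm K})$ about a positive temperature $T_{\rm K}$. If this is taken as an input, (22) gives

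$$\ln(\eta/\eta_0)\simeq\gamma_d\Big[\frac{v_{\rm m}}{f_{\rm V}(T-T_{\rm K})}\Big]^{1/(d-1)}.$$

This is the Vogel–Tammann–Fulcher equation for $d=2$ only.

The input, however, requires $\varepsilon$ to diverge at $T_{\rm K}$. If the work of forming a hole stays finite, holes are present at every $T>0$, as in Stillinger's argument against an ideal glass transition [19]. We then obtain

$$\ln(\eta/\eta_0)=(\gamma_d+o(1))\exp\frac{\varepsilon}{(d-1)T}. \tag{24}$$

Double exponentials of this kind have been used to fit measured viscosities [20].

## VIII. DISCUSSION AND CONCLUSIONS

Within the hole theory, the unification proposed in Ref. [3] can be derived, with two changes. The communal entropy and the free volume do vanish together, but their ratio is about $\varepsilon/T$ rather than $S/V$. The viscosity does diverge as they vanish, but with the power $1/(d-1)$ in the exponent. The Doolittle law is no longer an assumption, and no adjustable constant remains in (22) or (23).

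The thermodynamic part of the argument is elementary, and the value $\pi^2/9$ was anticipated in Ref. [6]. What is new is the proof of the sharp law for a dynamics that conserves the free volume, in every dimension and for all three measures of the fluidity. The essential step is in Sec. V: the disturbances needed at the different levels of a droplet add up rather than multiply. Moving a droplet then costs at most $C\sqrt a\,\Lambda^2$ in the exponent, against $\gamma_da$ for finding one.

The appearance of the Adam–Gibbs form does not mean that entropy alone causes the slowdown. Without the cage rule the thermodynamics is unchanged, yet $D_{\rm c}=1$ at every density.

The work has several limitations. We count only holes as free volume. The bounds (11) allow interactions among the holes, but the dynamical results assume random mixing. They concern the two-hole rule, and not the stricter three-hole rule first simulated in Ref. [4]. They describe stationary transport at a given hole fraction, and not aging. Finally, the laws are asymptotic, and our error terms decay slowly, so we make no claim about their accuracy at laboratory values of the free volume.
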